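# A traveling salesman theorem for Hölder curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balogh and Züst proved that a set lies on a $1/s$-Hölder curve if its covering numbers satisfy a Dini condition. We refine the covering numbers so that the condition becomes necessary and sufficient, for every compact metric space and with constants depending only on $s$. We also characterize the Hölder curves themselves by a packing condition. It follows that every connected attractor of an iterated function system is a $1/s$-Hölder curve, where $s$ is the similarity dimension, and that the Hölder dimension of a Peano continuum equals its $S$-dimension. These results answer questions of Badger–Naples–Vellis, Badger–Vellis and Banakh–Tuncali.

## 1. Introduction

Fix $s>0$. Throughout, $(Y,d)$ is a compact metric space of diameter $\Delta>0$, and $\delta_k=2^{-k}\Delta$ for $k\ge0$. We write $B(x,r)$ for the closed ball in $Y$, and $N(Y,r)$ for the least number of such balls of radius $r$ covering $Y$. Measures are finite positive Borel measures. Constants implicit in $\lesssim$ and $\asymp$ depend only on $s$.

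Let $L(Y)$ be the infimum of all $L$ for which there are a compact set $E\subset[0,L]$ and a surjection $f:E\to Y$ with
$$d(f(t),f(u))^s\le |t-u|\qquad(t,u\in E).\tag{1.1}$$
Define $L^*(Y)$ in the same way, but with $E=[0,L]$. Thus $L^*(Y)<\infty$ means that $Y$ is a $1/s$-Hölder curve.

If $s\ge1$ and $Y$ lies in a quasiconvex space $X$, then $L(Y)<\infty$ exactly when $Y$ is contained in a $1/s$-Hölder curve in $X$. In one direction, restrict the curve to the preimage of $Y$. In the other, fill each gap $(a,b)$ of $E$ with a constant-speed path of length at most $C_X(b-a)^{1/s}$, where $C_X$ is the quasiconvexity constant. The extension has Hölder constant at most $2C_X+1$. Arbitrary subsets of a complete space are handled by taking closures.

### Previous results

For $s=1$, subsets of rectifiable curves in Euclidean space were characterized by Jones [J] and Okikiolu [O]. For general $s\geq 1$, Balogh and Züst [BZ] proved that
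$$\sum_k N(Y,\delta_k)\,\delta_k^s<\infty\tag{1.2}$$
is sufficient in complete quasiconvex spaces. The Euclidean case is due to Badger and Vellis [BV1]. Badger, Naples and Vellis [BNV] showed that in $\mathbb R^N$ it suffices to count the cubes in which $Y$ is not flat. Neither condition is necessary: both fail for a square when $s=2$.

Balka and Keleti [BK] proved that $L(Y)$ is the supremum, over finite subsets of $Y$, of the least $s$-variation of an ordering of the subset. This is exact, but it leaves the task of finding the order in which to visit the points.

For parametrizations of $Y$ itself, [BNV, §1.3] asks for a metric, geometric or topological characterization of Hölder curves. The following partial results are known.

- Flat, lower Ahlfors $s$-regular continua in $\mathbb R^N$ of finite $\mathcal H^s$-measure are $1/s$-Hölder curves [BNV].
- So are connected Euclidean self-similar sets of dimension $s$ with the open set condition (Remes [R]). Badger and Vellis [BV2] extended this to self-similar sets in complete metric spaces with positive $\mathcal H^s$-measure. For a general connected attractor of similarity dimension $s$, they obtained every exponent below $1/s$ and left the endpoint open.
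- Banakh, Martyniuk, Nowak and Strobin [BMNS] proved that the Hölder dimension of a Peano continuum is at most twice its $S$-dimension. Banakh and Tuncali [BT, Problem 4.5] had asked whether the two are equal.

### New results

A *$\delta$-chain* is a finite sequence with consecutive distances at most $\delta$. For $r\ge\delta_k$, the *$k$-strand* $S_k(x,r)$ is the set of points joined to $x$ by a $\delta_k$-chain inside $B(x,r)$. It is compact, and we regard $k,x,r$ as part of its data. Radii larger than $\Delta$ are allowed.

Given a measure $\mu$, call $S_k(x,r)$ *light* if $\mu(S_k(x,r))<r^s$. Let $N_k(\mu)$ be the least cardinality of a subset of $Y$ meeting every light $k$-strand. Since $S_k(x,r)\supset S_k(x,\delta_k)=B(x,\delta_k)$, we have
$$N_k(\mu)\le N_k(0)=N(Y,\delta_k).$$
Put
$$D(Y)=\inf_\mu\Big(\mu(Y)+\sum_{k\ge0}N_k(\mu)\,\delta_k^s\Big).$$

There is a dual quantity that involves no measure. Let $P(Y)$ be the supremum of $\sum_i a_ir_i^s$ over finite families of strands $S_i=S_{k_i}(x_i,r_i)$ and weights $a_i\ge0$ such that
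$$\sum_i a_i\mathbf 1_{S_i}\le1,\qquad \sum_{i:\,k_i=k}a_ir_i^s\,\mathbf 1_{S_i}\le\delta_k^s\quad\text{for every }k.\tag{1.3}$$

**Theorem A.** *For every compact metric space $Y$,*
$$L(Y)\asymp D(Y)\asymp P(Y).$$
*In particular, for $s\ge1$, a compact subset $Y$ of a quasiconvex space lies on a $1/s$-Hölder curve if and only if $\sum_kN_k(\mu)\delta_k^s<\infty$ for some measure $\mu$ on $Y$.*

The Balogh–Züst theorem is the sufficiency statement with $\mu=0$.

For the curves themselves the answer is simpler. Let $C(x,r)$ be the connected component of $x$ in $B(x,r)$. Define
$$D^*(Y)=\inf\{\mu(Y):\ \mu(C(x,r))\ge r^s\text{ for all }x\in Y,\ 0<r\le\Delta\},$$
$$P^*(Y)=\sup\Big\{\sum_i r_i^s:\ \text{the sets }C(x_i,r_i)\text{ are pairwise disjoint},\ 0<r_i\le\Delta\Big\}.$$

**Theorem B.** *For every compact connected metric space $Y$,*
$$L^*(Y)\asymp D^*(Y)\asymp P^*(Y).$$
*In particular, $Y$ is a $1/s$-Hölder curve if and only if $P^*(Y)<\infty$.*

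Neither theorem assumes doubling, flatness or any ambient structure. Section 6 deduces positive answers to the questions of [BV2] and [BT]. It also shows that compact Ahlfors $s$-regular spaces of bounded turning are $1/s$-Hölder curves, and finds the exact replacement for (1.2) for products of homogeneous Cantor sets with cubes.

The main work is to construct the parametrization. Section 2 does this for weighted trees, and Sections 3 and 4 build suitable trees in $Y$. Section 5 completes the proofs of both theorems.

## 2. Walks in weighted trees

A *weighted tree* is a finite tree $T$ whose vertices are distinct points of a metric space, with a weight $m(e)\ge0$ on each edge. For distinct vertices $u,v$, let $T(u,v)$ consist of the edges of the path from $u$ to $v$, together with all edges of the subtrees hanging from interior vertices of that path. Call $T$ *admissible* if
$$d(u,v)^s\le m(T(u,v))\tag{2.1}$$
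for all $u\ne v$.

**Proposition 2.1.** *If $T$ is admissible, there are vertices $x_0,\dots,x_N$ and times $0=t_0\le\dots\le t_N\lesssim m(T)$ such that every vertex occurs, consecutive vertices are equal or adjacent, and $d(x_i,x_j)^s\le|t_i-t_j|$ for all $i,j$.*

A depth-first tour does not suffice, since it may descend a long path before collecting any of the hanging weight. We shall traverse each path up to six times and share the hanging subtrees among the traversals. The sharing uses the following special case of a theorem of Asinowski et al. [A]. We include their argument.

**Lemma 2.2.** *Given $w_0,\dots,w_n\ge0$, there is a colouring $\chi:\{0,\dots,n\}\to\{1,\dots,6\}$ such that, for every interval $I$ of indices, every $t\ge0$ and every colour $c$,*
$$\#\{i\in I:w_i>t,\ \chi(i)=c\}\ge\big\lfloor \tfrac1{16}\#\{i\in I:w_i>t\}\big\rfloor .$$

*Proof.* Insert the indices, in order of decreasing weight, into a list kept in the natural order. Maintain a partial colouring such that no 6 consecutive entries repeat a colour and any 16 consecutive entries contain all colours.

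Insert each new entry uncoloured. This preserves the first property. If the second fails for a colour $c$, it fails on a single run of exactly 16 entries. The middle six carry distinct colours other than $c$, so one of them is uncoloured. Give it colour $c$. It has at least five entries of the run on each side, so the first property persists and the second is restored for $c$. Repeat for the other colours if necessary.

At the end, colour the remaining entries arbitrarily. Each set $\{i:w_i>t\}$ was the list at some stage, and colours are never changed. ∎

A *walk* is a sequence of moves. Each move is labelled by an edge $e$, and either crosses $e$ or pauses at an endpoint of $e$. The *duration* $|W|$ is the sum of $m(e)$ over the moves of $W$. The distance between the first and last vertices of $W$ is denoted $\operatorname{disp}W$. A *segment* is a block of consecutive moves. A *loop* is a closed walk, possibly with no moves. Put
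$$q=\lceil8^s\rceil,\qquad \kappa=\frac1{16(q+1)(16q)^s}.$$

**Lemma 2.3.** *Let $T$ be a weighted tree with root $o$. Suppose that (2.1) holds whenever $u\neq v$ lies on the path from $o$ to $v$. For each $\rho\ge0$ there are loops $A,A'$ based at $o$ such that:*

(a) *together they cross every edge, and each edge labels at most six of their moves;*

(b) *$A$ stays within distance $2\rho$ of $o$, and $|A|\ge\min\{m(T),\kappa\rho^s\}$;*

(c) *$\operatorname{disp}W\le2(|W|/\kappa)^{1/s}$ for each initial or final segment $W$ of either loop;*

(d) *$\operatorname{disp}W\le8(|W|/\kappa)^{1/s}$ for each segment $W$ of either loop.*

*Moreover, $A'$ can be taken trivial if $\rho\ge R:=\max_v d(o,v)$.*

*Proof.* We induct on the number of edges. With no edges, take both loops trivial.

Otherwise let $o=v_0,\dots,v_n$ be the path to a vertex at distance $R$ from $o$, and write $e_i=v_{i-1}v_i$. Deleting these edges leaves trees $T_i$ rooted at $v_i$, and each satisfies the hypothesis. Put
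$$w_i=m(T_i),\qquad h_i=\max_{l\le i}d(o,v_l).$$
Apply the induction hypothesis to $T_i$ with parameter $h_i/2$, obtaining loops $A_i,A_i'$. Then $A_i$ stays within $2h_i$ of $o$. Let $\chi$ be the colouring from Lemma 2.2.

*The key estimate.* We claim that for $0\le a<b\le n$ and each colour $c$,
$$\sum_{a<l\le b}m(e_l)+\sum_{a<l<b,\ \chi(l)=c}|A_l|\ \ge\ \kappa\, d(v_a,v_b)^s.\tag{2.2}$$
Write $\ell=d(v_a,v_b)$ and $\tau=\kappa(\ell/8)^s$. It suffices to bound the left side below by $q\tau$.

Let $a'$ be the largest index in $[a,b]$ with $h_{a'}\le\ell/4$, or put $a'=a$ if there is none. Then $d(v_a,v_{a'})\le\ell/2$, so $d(v_{a'},v_b)\ge\ell/2$. For $a'<l<b$ we have $h_l>\ell/4$, and hence $|A_l|\ge\min\{w_l,\tau\}$ by (b).

If at least $16q$ indices in $(a',b)$ have $w_l>\tau$, then at least $q$ of them have colour $c$, and we are done. Otherwise these indices cut $[a',b]$ into at most $16q$ intervals. One of them, say $[i,j]$, has $d(v_i,v_j)\ge\ell/(32q)$, and $w_l\le\tau$ for $i<l<j$. Integrating Lemma 2.2 over $0\le t\le\tau$ gives
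$$\sum_{i<l<j,\ \chi(l)=c}w_l\ge\frac1{16}\sum_{i<l<j}w_l-\tau.$$
By (2.1), the left side of (2.2) is therefore at least
$$\tfrac1{16}\,m(T(v_i,v_j))-\tau\ \ge\ \tfrac1{16}\big(\ell/(32q)\big)^s-\tau\ \ge\ q\tau.$$
This proves (2.2).

*The construction.* The *long loop* makes four passes along the path, numbered 1 to 4:
$$v_0\to v_n\to v_0\to v_n\to v_0.$$
If $\rho<R$, we also form a *short loop*. Let $j$ be the first index with $h_j>\rho$. Pass 5 goes from $v_0$ to $v_{j-1}$ and ends with a pause labelled $e_j$. Pass 6 returns to $v_0$.

Insert $A_i$ at $v_i$ in pass $\chi(i)$, provided that this pass exists and visits $v_i$. Insert every remaining $A_i$, and every $A_i'$, at $v_i$ in pass 2.

If $\rho<R$, let $A$ be the resulting short loop and $A'$ the resulting long loop. If $\rho\ge R$, let $A$ be the long loop and let $A'$ be trivial.

*Proof of (a).* Each $A_i$ and each $A_i'$ is inserted exactly once. Each $e_i$ is crossed four times by the long loop and labels at most two further moves.

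*Proof of (b).* If $\rho\ge R$, then $A$ stays within $\rho$ of $o$, and $|A|\ge m(T)$ by (a). Otherwise $A$ stays within $2h_{j-1}\le2\rho$ of $o$. Applying (2.2) with $a=0$, $b=j$, $c=5$ gives $|A|\ge\kappa\rho^s$.

*Proof of (c).* Suppose that an initial segment $W$ ends during pass 1, 5 or 6, at $v_i$ or inside $A_i$. Then $\operatorname{disp}W\le2h_i$. For every $l\le i$, the segment $W$ contains the part of pass 1 or 5 from $v_0$ to $v_l$. Hence $|W|\ge\kappa h_i^s$ by (2.2).

Any other initial segment contains all of pass 1. It therefore has $|W|\ge\kappa R^s$ and $\operatorname{disp}W\le R$. Final segments are treated in the same way, using passes 4 and 6.

*Proof of (d).* If $W$ lies inside one inserted loop, use the induction hypothesis. Otherwise $W$ splits into a final segment of an inserted loop, at most four pieces each running along one pass between vertices of the path, and an initial segment of an inserted loop. Some pieces may be absent. By (c) for the inserted loops and (2.2) for the passes,
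$$\operatorname{disp}W\le(2+4+2)(|W|/\kappa)^{1/s}.\qquad∎$$

To prove Proposition 2.1, choose any root and take $\rho=R$. Let $x_0,\dots,x_N$ be the successive vertices of $A$, and let $t_i$ be $8^s/\kappa$ times the duration of the first $i$ moves. Then $t_N\le6\cdot8^s m(T)/\kappa$ by (a), and (d) is the required inequality.

## 3. A clustering lemma

We need to replace overlapping connected sets by disjoint ones without enlarging them too much. The proof combines ball growing, as in [AP], with an assignment in successive layers, as in work on connected clustering [DE]. In this section, connectedness refers to induced subgraphs.

**Lemma 3.1.** *Let $p\ge1$ and $g\ge2$ be integers. Let $H$ be a finite graph whose vertices are points of a metric space, with vertex weights $w\ge1$ and edges of length at most $1$. Suppose that every vertex lies in a connected set of diameter at most $1$ and weight at least $g^p$. Then the vertices can be partitioned into connected sets of weight at least $g^p$ and diameter at most $4pg7^p$.*

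*Proof.* Choose a maximal disjoint family of connected sets of weight at least $g^p$ and diameter at most $2\cdot7^p$. Call them *cores*, and let $U$ be the set of remaining vertices.

For $x,y\in U$, let $\sigma(x,y)\in[0,\infty]$ be the least diameter of a connected subset of $U$ containing both. This satisfies the triangle inequality. The ball $\beta(x,r)=\{y\in U:\sigma(x,y)\le r\}$ is connected and has diameter at most $2r$.

By maximality $w(\beta(x,7^p))<g^p$, while $w(\beta(x,1))\ge1$. So we can choose $j=j(x)\in\{0,\dots,p-1\}$ with
$$w(\beta(x,7^{j+1}))<g\,w(\beta(x,7^j)).\tag{3.1}$$
For each $j$, take a maximal set $X_j\subset\{x:j(x)=j\}$ for which the balls $\beta(x,7^j)$ are disjoint. Put $W_x=\beta(x,3\cdot7^j)$ for $x\in X_j$. Every ball $\beta(y,1)$ is contained in some $W_x$ with $x\in X_{j(y)}$.

In any nonempty subset of $X_j$, choose $x$ minimizing $w(\beta(x,7^j))$. If $W_{x'}$ meets $W_x$, then $\beta(x',7^j)\subset\beta(x,7^{j+1})$. By (3.1), this happens for fewer than $g$ members $x'$ of the subset. Removing such points $x$ successively and colouring in reverse order, we split $\{W_x:x\in X_j\}$ into $g$ families of pairwise disjoint sets. Altogether there are $pg$ families.

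Start with the cores as parts and process one family in each round. For each $W$ in the family, consider the components of its unassigned portion. If a component has a neighbour assigned before this round, add the component to the part containing one such neighbour.

The parts stay connected. Each added vertex is within $6\cdot7^{p-1}+1\le7^p$ of the previous version of its part. The final diameters are therefore at most $2\cdot7^p+2pg7^p\le4pg7^p$.

It remains to see that every $y\in U$ is assigned. By maximality, the connected set provided for $y$ by the hypothesis meets a core. So some path of diameter at most $1$ joins $y$ to a core. Consider a round in which a set $W\supset\beta(y,1)$ is processed. If $y$ is still unassigned, the portion of the path before its first assigned vertex lies in $\beta(y,1)$. Hence $y$ is assigned in that round. ∎

## 4. Construction of the trees

**Proposition 4.1.** *Let $\mu$ be a measure on $Y$ with*
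$$M:=\mu(Y)+\sum_kN_k(\mu)\delta_k^s<\infty.$$
*Let $K\ge3$ and $\varepsilon=\delta_K$. There is an admissible tree $T$ whose vertex set is a $2\varepsilon$-dense subset of $Y$, with $m(T)\lesssim M$.*

*If, in addition, $Y$ is connected and $\mu(C(x,r))\ge r^s$ for all $x$ and $0<r\le\Delta$, then all edges can be taken to have length at most $5\varepsilon$.*

*Proof.* Fix an integer $p>s$. Choose an integer $g\ge2$ so large that
$$\lambda:=20pg7^p\quad\text{and}\quad n:=g^p\quad\text{satisfy}\quad\lambda^s\le n.$$
Put $\theta=1/200$. These constants depend only on $s$. We write $|e|$ for the distance between the two points of a pair $e$.

**Step 1: bridges.** Let $Z_k$ be a set of $N_k(\mu)$ points meeting every light $k$-strand. Each $\delta_k$-chain component of $Y$ equals $S_k(x,r)$ for all large $r$, and this strand is light once $r^s>\mu(Y)$. So there are at most $\#Z_k$ such components. For $k=0$ there is just one.

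For $1\le k\le K$, inside each $\delta_{k-1}$-chain component, link the $\delta_k$-chain components in a tree pattern by pairs of points at distance at most $\delta_{k-1}$. Call all these pairs *bridges*. Then
$$\sum_{b\text{ a bridge}}|b|^s\le\sum_{k\geq 1}\#Z_k\,\delta_{k-1}^s\le2^sM.$$

For $0\le k\le K$, a *$k$-step* is a pair of points that is a bridge or has length at most $\delta_k$. Any two points are joined by a sequence of $k$-steps. Let $\sigma_k(x,y)$ be the infimum of the diameters of such sequences. Then $\sigma_k$ is a metric and $\sigma_k\ge d$, with equality on $k$-steps. Also
$$\sigma_k(x,y)\le2r\qquad\text{for }y\in S_k(x,r).\tag{4.1}$$
The set $U_k(x,r)=\{y:\sigma_k(x,y)<r\}$ is open. Each of its points is joined to $x$ by $k$-steps inside it.

Form a measure $\nu$ by adding to $\mu$ an atom of mass $\delta_k^s$ at each point of $Z_k$, for all $k\ge0$, and an atom of mass $|b|^s$ at both ends of each bridge $b$. Then $\nu(Y)\lesssim M$. Since $B(x,\delta_k)$ is a $k$-strand, we have $\nu(B(x,\delta_k))\ge\delta_k^s$ for all $x$ and $k$. As $U_k(x,r)$ contains the open ball of radius $\min\{\delta_k,r\}$ about $x$, it follows that
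$$\nu(U_k(x,r))\ge\big(\tfrac12\min\{\delta_k,r\}\big)^s.\tag{4.2}$$

**Step 2: merging clusters.** Let $V\subset Y$ be maximal with pairwise distances greater than $2\varepsilon$. It has at least two points, since $4\varepsilon<\Delta$. Assigning points to a nearest element of $V$, with a fixed rule for ties, gives a Borel partition into cells $Y_v$ with
$$B(v,\varepsilon)\subset Y_v\subset B(v,2\varepsilon).$$
In particular $\nu(Y_v)\ge\varepsilon^s$, so $\#V\,\varepsilon^s\lesssim M$.

Put $R_j=4\varepsilon\lambda^j$, and let $J$ be the first index with $R_J>\Delta/2$. We construct forests $F_0\subset\dots\subset F_J$ on $V$. A *cluster of level $j$* is the union of the cells belonging to a component of $F_j$. Clusters of different levels are regarded as different objects. Every cluster $Q$ of level $j$ will satisfy
$$\operatorname{diam}Q\le R_j,\qquad \nu(Q)\ge(\theta R_j)^s/n.\tag{4.3}$$
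The forest $F_0$ with no edges has this property.

Suppose that $F_j$ is given, with $j<J$, and write $R=R_j$. Choose a point $x_Q$ in each cluster $Q$ of level $j$. Let $\mathcal N_k(Q)$ be the family of level-$j$ clusters meeting $U_k(x_Q,R)$. Let $k(Q)$ be the largest $k\le K$ for which this family has total $\nu$-mass at least $(\theta R)^s$. By (4.2), $k=0$ qualifies.

Declare two members of $\mathcal N_{k(Q)}(Q)$ adjacent if a $k(Q)$-step joins them. The resulting graph is connected. Choose in it a tree $H_Q$ that contains $Q$ and has $\min\{n,\#\mathcal N_{k(Q)}(Q)\}$ vertices. By (4.3) and the choice of $k(Q)$, its total mass is at least $(\theta R)^s$. For each edge of $H_Q$, fix a $k(Q)$-step realizing it. We say that these fewer than $n$ steps are *proposed by $Q$*.

Identify each cluster with its chosen point. The vertices of $H_Q$ then lie in $B(x_Q,2R)$. Apply Lemma 3.1 to $H=\bigcup_QH_Q$, with metric $d/(4R)$ and weights $n\nu(Q)/(\theta R)^s$. The union of the clusters in each resulting part has diameter at most $16pg7^pR+2R\le\lambda R$. Its mass is at least $(\theta R)^s\ge(\theta\lambda R)^s/n$.

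Take a spanning tree of each part in $H$. For each of its edges, take a proposed step $\{y,y'\}$ realizing it, and add to $F_j$ the edge $vv'$, where $y\in Y_v$ and $y'\in Y_{v'}$. This gives a forest $F_{j+1}$ satisfying (4.3).

Finally, extend $F_J$ to a tree $T$ on $V$, using edges obtained in the same way from $K$-steps. Distinct edges of $T$ come from distinct steps. Each edge is at most $4\varepsilon$ longer than its step.

Under the additional hypotheses of the proposition there are no bridges. Moreover $U_K(x,R)\supset C(x,R/3)$, which has mass at least $(R/3)^s$. So $k(Q)=K$ for every $Q$, and every edge has length at most $5\varepsilon$.

**Step 3: the cost of the edges.** Fix $1\le k\le K$. We claim that, counting over all levels $j<J$,
$$\#\{Q:k(Q)=k-1\}\le n\,\#Z_k.\tag{4.4}$$

Let $Q$ be such a cluster, of level $j$. Write $R=R_j$, $x=x_Q$ and $U=U_k(x,R)$. By the maximality of $k(Q)$, we have $\nu(U)<(\theta R)^s$, and $U$ meets fewer than $n$ clusters of level $j$.

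By (4.2), $\delta_k<R/100$. By the definition of $\nu$, each bridge with an end in $U$ has length less than $\theta R$. Thus every $k$-step starting in $U$ has length less than $R/100$.

Since $R\le\Delta/2$, some point of $Y$ lies outside $U$. Following $k$-steps from $x$ towards it, we find $y$ with
$$R/10\le\sigma_k(x,y)<11R/100.$$
By (4.1), the strands $S_k(x,R/100)$ and $S_k(y,R/100)$ lie in $U$, so they are light. They therefore contain points $z_Q$ and $z_Q'$ of $Z_k$. By (4.1) again,
$$z_Q,z_Q'\in U_k(x_Q,R/5),\qquad\sigma_k(z_Q,z_Q')\ge R/20.\tag{4.5}$$

Let $b_j$ be the number of clusters of level $j$ counted in (4.4). For each of them, $U_k(x_Q,R)$ contains fewer than $n$ of the chosen points of level $j$. So we can greedily select at least $b_j/n$ of these clusters whose chosen points have pairwise $\sigma_k$-distances at least $R$.

Let $\pi(r)$ be the largest size of a subset of $Z_k$ with pairwise $\sigma_k$-distances at least $r$. Take such a set of size $\pi(R)$. For each selected $Q$, delete its points in $U_k(x_Q,R/2)$, of which there is at most one. Then insert $z_Q$ and $z'_Q$ for all selected $Q$. By (4.5), the new set has pairwise $\sigma_k$-distances at least $R/20$. Since $\lambda\ge20$,
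$$b_j/n\le\pi(R_j/\lambda)-\pi(R_j).$$
The right side telescopes in $j$, and $\pi\le\#Z_k$. This proves (4.4).

Each step used in $T$ has length at most $\varepsilon$, or is a bridge, or has length at most $\delta_{k(Q)}$ and was proposed by a cluster $Q$ with $k(Q)<K$. Consequently
$$\sum_{e\in T}|e|^s\lesssim\#V\,\varepsilon^s+\sum_b|b|^s+n^2\sum_{k=1}^K\#Z_k\,\delta_{k-1}^s\lesssim M.$$

**Step 4: the weights.** Assign each vertex to one incident edge, and put
$$m(e)=(6|e|)^s+n(3\lambda/\theta)^s\sum_{v\text{ assigned to }e}\nu(Y_v).$$
Then $m(T)\lesssim M$.

To check (2.1), let $\ell=d(u,v)>0$. If the path from $u$ to $v$ has an edge of length at least $\ell/6$, we are done. Otherwise it has a vertex $z$ at distance at least $\ell/3$ from both $u$ and $v$. Also $\ell>12\varepsilon$, because all edges are longer than $2\varepsilon$.

Thus $R_0<\ell/3<R_J$, and we may choose $j$ with $R_j<\ell/3\le\lambda R_j$. By (4.3), the component of $F_j$ containing $z$ avoids $u$ and $v$. Hence all edges incident to its vertices lie in $T(u,v)$. Using (4.3) once more,
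$$m(T(u,v))\ge(3\lambda R_j)^s\ge\ell^s.\qquad∎$$

## 5. Proofs of Theorems A and B

### From measures to maps

**$L\lesssim D$.** Let $\mu$ and $M$ be as in Proposition 4.1. For each $K\geq 3$, Propositions 4.1 and 2.1 give a finite set
$$\Gamma_K=\{(t_i,x_i)\}\subset[0,cM]\times Y,$$
where $c$ depends only on $s$. Its projection to $Y$ is $2\delta_K$-dense, and any two of its points satisfy $d(x,x')^s\le|t-t'|$.

A subsequence converges in the Hausdorff metric to a compact set $\Gamma$, which satisfies the same inequality and projects onto $Y$. So $\Gamma$ is the graph of a surjection $f:E\to Y$ satisfying (1.1), and $L(Y)\le cM$.

**$L^*\lesssim D^*$.** Let $Y$ be connected, and let $\mu$ be as in the definition of $D^*$. Since $C(x,r)\subset S_k(x,r)$, every light strand has radius greater than $\Delta$ and equals $Y$. Thus $N_k(\mu)=1$. As $\mu(Y)\ge\Delta^s$, we get $M\lesssim\mu(Y)$.

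Construct $f$ as above, now with $d(x_i,x_{i+1})\le5\delta_K$. Let $(a,b)$ be a gap of $E$. Along the subsequence, choose consecutive times $t_i\le(a+b)/2<t_{i+1}$. They converge to $a$ and $b$, so $x_i\to f(a)$ and $x_{i+1}\to f(b)$. Hence $f(a)=f(b)$. Extending $f$ by a constant on each gap preserves (1.1) and gives a parametrization by an interval.

### From maps to measures

Let $f:E\to Y$ be a surjection satisfying (1.1). We may assume that $\min E=0$ and $\max E=L$. Note that $\Delta^s\le L$. Put $\bar f(t)=f(\max(E\cap[0,t]))$, and let $\mu$ be the image under $\bar f$ of Lebesgue measure on $[0,L]$.

**$D\lesssim L$.** Let $G_k$ consist of $L$ and the left endpoints of the gaps of $E$ longer than $\delta_k^s$. Suppose that $S=S_k(f(t),r)$ misses $f(G_k)$. Let $a$ be the first point of $G_k$ with $a\ge t$.

Take $u\in E$ with $t\le u\le\min\{a,t+r^s\}$. The compact set $E\cap[t,u]$ has no gap longer than $\delta_k^s$, so it contains a $\delta_k^s$-chain from $t$ to $u$. By (1.1), $f(u)\in S$.

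Since $f(a)\notin S$, we must have $a>t+r^s$. Therefore $\bar f([t,t+r^s])\subset S$, and $S$ is not light. This shows that $N_k(\mu)\le\#G_k$. Summing a geometric series for each gap gives
$$\sum_kN_k(\mu)\delta_k^s\lesssim\Delta^s+\sum_{\text{gaps }(a,b)}(b-a)\le2L.$$

**$D^*\le L^*$.** If $E=[0,L]$, then $f$ maps the interval $[t-r^s,t+r^s]\cap[0,L]$ into $C(f(t),r)$. For $r\le\Delta$, this interval has length at least $r^s$.

### Duality

The inequality $P^*\le D^*$ is immediate from the definitions.

For $P\le D$, take a measure $\mu$ and a family satisfying (1.3). Integrating the first constraint shows that the strands which are not light contribute at most $\mu(Y)$ to $\sum a_ir_i^s$. Summing the second constraint over a smallest set meeting all light $k$-strands shows that these strands contribute at most $N_k(\mu)\delta_k^s$.

For the reverse inequalities we use a standard form of linear programming duality.

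**Lemma 5.1.** *Let $\Omega$ be compact and metrizable. Let $(h_i)_{i\in I}$ be nonzero functions on $\Omega$, each a finite positive combination of indicators of closed sets, and let $c_i>0$. Suppose that $\sum a_ic_i\le P<\infty$ for all finitely supported families $a_i\ge0$ with $\sum a_ih_i\le1$. Then some measure $\omega$ satisfies $\omega(\Omega)\le P$ and $\int h_i\,d\omega\ge c_i$ for all $i$.*

*Proof.* For finite $I$, the vector $(h_i(x))_i$ takes finitely many values, and the assertion is finite-dimensional linear programming duality. In general, the measures of mass at most $P$ form a weak-* compact set. Each constraint defines a closed subset of it, because $h_i$ is upper semicontinuous. Now apply the finite intersection property. ∎

We also use the following consequence of the triangle inequality:
$$r'\le r,\quad S_k(x,r)\cap S_k(y,r')\ne\emptyset\quad\Longrightarrow\quad y\in S_k(x,3r).\tag{5.1}$$
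The same holds with $C$ in place of $S_k$.

**$D\lesssim P$.** Assume that $P(Y)<\infty$. Let $\Omega=Y\times\{-1,0,1,\dots,\infty\}$. To a strand $S=S_k(x,r)$ associate
$$h=\mathbf 1_{S\times\{-1\}}+(r/\delta_k)^s\,\mathbf 1_{S\times\{k\}},\qquad c=r^s.$$
Apply Lemma 5.1. Let $\mu$ be the restriction of $\omega$ to $Y\times\{-1\}$, and let $\delta_k^s\zeta_k$ be its restriction to $Y\times\{k\}$. Viewed as measures on $Y$, they satisfy
$$\mu(Y)+\sum_k\delta_k^s\zeta_k(Y)\le P(Y),\qquad \mu(S)+r^s\zeta_k(S)\ge r^s\quad\text{for all }S=S_k(x,r).$$

Fix $k$. Consider the $k$-strands whose radius has the form $2^j\delta_k$, $j\ge0$, and whose $\zeta_k$-mass is at least $1/2$. Select a disjoint family greedily, exhausting each radius before passing to the next larger one. The set $Z_k$ of selected centres has at most $2\zeta_k(Y)$ points. By (5.1), $Z_k$ meets $S_k(x,3r)$ for every strand $S_k(x,r)$ under consideration.

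Put $\mu'=2\cdot6^s\mu$, and let $S_k(x,R)$ be light for $\mu'$. Since $\delta_{k+2}\le R/4$, there is $r=2^j\delta_{k+2}$ with $j\ge0$ and $R/6<r\le R/3$. The strand $S_{k+2}(x,r)$ has $\mu$-mass less than $r^s/2$, and hence $\zeta_{k+2}$-mass greater than $1/2$. So $Z_{k+2}$ meets $S_{k+2}(x,3r)\subset S_k(x,R)$.

Thus $N_k(\mu')\le2\zeta_{k+2}(Y)$, which gives $D(Y)\lesssim P(Y)$.

**$D^*\le3^sP^*$.** Assume that $P^*(Y)<\infty$. Suppose that a finite family satisfies $\sum_i a_i\mathbf 1_{C(x_i,3r_i)}\le1$, where $a_i\ge 0$ and $\Delta/3\ge r_1\ge r_2\ge\cdots$. Write $C_i=C(x_i,r_i)$. Evaluating at $x_i$ and using (5.1), we get
$$\sum_{j\le i,\ C_j\cap C_i\ne\emptyset}a_j\le1.$$
We can therefore choose successively Borel sets $I_i\subset[0,1]$ of measure $a_i$, such that $I_i\cap I_j=\emptyset$ whenever $j<i$ and $C_j$ meets $C_i$.

For each $t\in[0,1]$, the sets $C_i$ with $t\in I_i$ are disjoint. Integrating over $t$ gives $\sum a_ir_i^s\le P^*(Y)$. By Lemma 5.1, some measure $\omega$ of mass at most $P^*(Y)$ satisfies $\omega(C(x,3r))\ge r^s$ for all $x$ and $0<r\le\Delta/3$. Take $\mu=3^s\omega$.

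This completes the proofs of Theorems A and B. ∎

## 6. Applications

The first application solves the endpoint problem of Badger and Vellis [BV2]. The maps need not be similarities, and no separation condition is assumed.

**Corollary 6.1.** *Let $Y$ be the attractor of finitely many contractions $\phi_i$ of a complete metric space, and suppose that $\sum_i(\operatorname{Lip}\phi_i)^s=1$. If $Y$ is connected, then it is a $1/s$-Hölder curve.*

*Proof.* We may assume that $Y$ is not a point. Then it has no isolated points, so constant maps can be discarded without changing the attractor. Put $\ell_i=\operatorname{Lip}\phi_i>0$ and $\ell=\min_i\ell_i$. Let $\mu$ be the image, under the coding map, of the Bernoulli measure with weights $\ell_i^s$.

Given $x\in Y$ and $0<r\le\Delta$, take the shortest prefix $i_1\dots i_j$ of an address of $x$ with $\ell_{i_1}\cdots\ell_{i_j}\Delta\le r$. The set $\phi_{i_1}\circ\dots\circ\phi_{i_j}(Y)$ is connected, contains $x$ and has diameter at most $r$. Hence
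$$\mu(C(x,r))\ge(\ell_{i_1}\cdots\ell_{i_j})^s\ge(\ell r/\Delta)^s.$$
Apply Theorem B. ∎

For a Peano continuum $Y$, let $\mathsf S(r)$ be the least number of connected sets of diameter at most $r$ covering $Y$. Its *$S$-dimension* is $\limsup_{r\to0}\log\mathsf S(r)/\log(1/r)$. Its *Hölder dimension* is the infimum of the $s$ for which it is a $1/s$-Hölder curve. The next result removes the factor 2 in [BMNS] and solves [BT, Problem 4.5].

**Corollary 6.2.** *A metric Peano continuum with $\sum_k\mathsf S(\delta_k)\delta_k^s<\infty$ is a $1/s$-Hölder curve. The Hölder dimension of every metric Peano continuum equals its $S$-dimension.*

*Proof.* For each $k$, place an atom of mass $(2\delta_k)^s$ in each member of an optimal connected cover at scale $\delta_k$. The total mass is finite. If $\delta_k\le r\le2\delta_k$, then $C(x,r)$ contains a member of this cover, so it has mass at least $r^s$. Theorem B gives the first assertion.

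The series converges whenever $s$ exceeds the $S$-dimension. Conversely, cutting the domain of a $1/s$-Hölder parametrization into equal intervals gives $\mathsf S(r)=O(r^{-s})$. ∎

A space has *bounded turning* if, for some $c\ge1$, any two points $x,y$ lie in a connected set of diameter at most $c\,d(x,y)$. In that case $B(x,r/c)\subset C(x,r)\subset B(x,r)$, so Theorem B gives the following at once.

**Corollary 6.3.** *For a compact space $Y$ of bounded turning, the following are equivalent:*

1. *$Y$ is a $1/s$-Hölder curve.*
2. *Some measure satisfies $\mu(B(x,r))\ge r^s$ for all $x\in Y$ and $0<r\le\Delta$.*
3. *The sums $\sum r_i^s$ over disjoint families of balls $B(x_i,r_i)$ with $r_i\le\Delta$ are bounded.*

*In particular, every compact Ahlfors $s$-regular space of bounded turning is a $1/s$-Hölder curve.*

Finally, we evaluate the criterion of Theorem A on a family of examples. Let $b\ge2$ be an integer, and let $1=\ell_0>\ell_1>\cdots$ tend to $0$. On $F=\{1,\dots,b\}^{\mathbb N}$, let two sequences have distance $\ell_j$ if their longest common prefix has length $j$.

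**Corollary 6.4.** *Let $q$ be an integer with $1\le q<s$, and give $Y=F\times[0,1]^q$ the maximum metric. Then $L(Y)<\infty$ if and only if*
$$\sum_k\big(N(Y,2^{-k})\,2^{-ks}\big)^{s/(s-q)}<\infty.$$

*Proof.* Here $\delta_k=2^{-k}$. The balls of radius $\delta_k$ partition $F$ into $n_k$ sets, each of uniform Bernoulli measure $1/n_k$. A $k$-strand of radius $r$ is the product of one of these sets with a ball of radius $r$ in the cube. Put $r_k=n_k^{-1/(s-q)}$. Since $N(Y,\delta_k)\asymp n_k\delta_k^{-q}$, the stated condition is equivalent to $\sum_kr_k^{-s}\delta_k^s<\infty$.

Let $\mu$ be the product of the Bernoulli and Lebesgue measures. A $k$-strand of radius $r\le r_k$ has mass at least $r^q/n_k\ge r^s$. So light $k$-strands have radius greater than $r_k$, and
$$N_k(\mu)\lesssim n_kr_k^{-q}=r_k^{-s}.$$
Theorem A gives sufficiency.

Conversely, suppose that $L(Y)<\infty$, and take $\mu$ from Theorem A. Then $N(Y,\delta_k)=O(\delta_k^{-s})$, so $r_k/\delta_k$ is bounded away from zero. Fix $c$ so large that $cr_k\ge\delta_k$ for all $k$ and $c^{s-q}\ge2\cdot3^q\mu(Y)$.

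There are at least $n_k(3cr_k)^{-q}=(3c)^{-q}r_k^{-s}$ disjoint $k$-strands of radius $cr_k$. At most $\mu(Y)(cr_k)^{-s}$ of them fail to be light. Hence $N_k(\mu)\ge\frac12(3c)^{-q}r_k^{-s}$, which proves necessity. ∎

For example, take $1<s<2$, $q=1$, $b=2$ and $\ell_j=(2^j(j+1)^\alpha)^{-1/(s-1)}$ with $\alpha\ge0$. Then $F$ is bi-Lipschitz equivalent to a Cantor set in the line, so $Y$ may be regarded as a planar set. The quantity $N(Y,2^{-k})2^{-ks}$ is comparable to $k^{-\alpha}$. Condition (1.2) requires $\alpha>1$, whereas $Y$ lies on a $1/s$-Hölder curve exactly when $\alpha>1-1/s$.
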